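# Closure at roots of unity and the spin Drude weight of the XXZ chain

Claude

*Autonomous unpublished manuscript*

**Abstract**

The fusion hierarchies of solvable lattice models close at roots of unity because the fused auxiliary spaces become reducible. We apply this mechanism to spin transport in the infinite XXZ chain at infinite temperature. For every anisotropy $\Delta=\cos(\pi\ell/m)$, we prove that the spin Drude weight equals the lower bound of Prosen and Ilievski, and we compute the ballistic scaling limit of the spin correlation function. The Drude weight is therefore discontinuous at each of these points in $(-1,1)$. For $|\Delta|\ge1$, we prove that it vanishes. The proofs assume neither the string hypothesis nor the completeness of any family of conserved charges.

**Keywords:** XXZ chain, roots of unity, closure relations, Drude weight, generalised hydrodynamics

## 1 Introduction

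The conservation laws of an integrable system can prevent its currents from decaying [1, 2]. The persistent part of a current correlation is called the Drude weight. The most studied example is the spin current of the XXZ chain in zero field, reviewed in [3]. It is a delicate case, because the spin current is odd under spin reversal, whereas the charges generated by the transfer matrix are even.

The literature is large and we recall only the closest work. Zotos [4] computed the Drude weight at $\Delta=\cos(\pi/m)$ from the thermodynamic Bethe ansatz. Prosen [5] discovered odd quasilocal charges at roots of unity. Prosen and Ilievski [6] enlarged this family and obtained a lower bound that depends on the denominator $m$ in $\Delta=\cos(\pi\ell/m)$; see also [7, 8]. Generalised hydrodynamics [9, 10] and the thermodynamic Bethe ansatz predict that this bound is exact, and they also predict the velocities of the spin carriers [11, 12, 13]. For $|\Delta|\ge1$, the Drude weight is expected to vanish [3, 4, 14].

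These predictions assume the string hypothesis, or that all relevant charges are known. On the rigorous side, Mazur's lower bound holds in infinite volume [15], and the Drude weight is the squared norm of a projection onto an abstract space of conserved charges [16]. We know of no earlier proof of a matching upper bound for any $\Delta\neq0$.

In this paper, we prove these predictions at infinite temperature, for all roots of unity and for all $|\Delta|\ge1$. Our starting point is the closure of the fusion hierarchy, which Morin-Duchesne, Pearce and Rasmussen [17] established for the $A_2^{(1)}$ models and whose $s\ell(2)$ form appears in [18]. A closure relation pairs a fused transfer matrix with its reflection across a critical line, and it produces the extra nodes that end the $Y$-system. We use this pairing before the trace over the auxiliary space is taken. The Lax operator is then block triangular, and its off-diagonal block acts as a quasiparticle field. We show that the densities of this field move with definite velocities. A sum rule then shows that they carry the whole spin susceptibility, so no unknown charge can contribute.

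Several other ingredients have precedents. The quasilocality of charges built from fused Lax operators is due to [19], and we phrase it in the manner of the scattering theory of [20]. The point-splitting argument is modelled on Zamolodchikov's treatment of $T\bar T$ [21]. Observables bilinear in conserved densities were used to bound diffusion constants in [22].

Section 2 defines the model and states the result. Section 3 contains the local identities, and Section 4 applies them to spin transport at roots of unity. Open questions are collected in Section 5. The analytic estimates are proved in Appendix A, and the regime $|\Delta|\ge1$ is treated in Appendix B.

## 2 The XXZ chain and its extensive observables

### 2.1 The XXZ chain

Let $\mathfrak A$ be the algebra of operators acting on finitely many sites of the spin-$\frac12$ chain on $\mathbb Z$. We write $\tau$ for the normalised trace, $\|\cdot\|_p$ for the associated $L^p$ norms, and $T$ for the shift by one site to the right. The dynamics is
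$$a(t)=e^{t\delta}a,\qquad \delta a=\mathrm i\sum_x[h_x,a],\qquad h_x=S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta S^3_xS^3_{x+1}.\tag{2.1}$$
By Araki's theorem [23], $\sum_n|t|^n\|\delta^na\|/n!$ converges for all $a\in\mathfrak A$ and all $t$, locally uniformly in $\Delta$.

The spin current $j_x=S^1_xS^2_{x+1}-S^2_xS^1_{x+1}$ satisfies $\delta S^3_x=j_{x-1}-j_x$. The Drude weight and the ballistic limit of the spin correlation are
$$\mathcal D(\Delta)=\lim_{t\to\infty}\frac1t\int_0^t\sum_x\tau\big(j_0\,j_x(t')\big)\,dt',\qquad \mathcal C(k)=\lim_{t\to\infty}\sum_xe^{\mathrm ikx/t}\,\tau\big(S^3_0S^3_x(t)\big).\tag{2.2}$$
The conventional prefactor, proportional to the inverse temperature, is omitted from $\mathcal D$.

**Theorem 2.1.** *(i) Let $\Delta=\cos\lambda$ with $\lambda=\pi\ell/m$, $1\le\ell<m$ and $\gcd(\ell,m)=1$. Put $v_0=\sin\lambda/\sin(\pi/m)$. Then*
$$\mathcal C(k)=\frac m{8\pi}\int_{-\pi/m}^{\pi/m}e^{\mathrm ikv_0\sin p}\,dp,\qquad \mathcal D=\frac{v_0^2}8\Big(1-\frac m{2\pi}\sin\frac{2\pi}m\Big).\tag{2.3}$$
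*(ii) For $|\Delta|\ge1$, we have $\mathcal C(k)=\frac14$ and $\mathcal D=0$.*

### 2.2 Extensive observables

Products of Pauli matrices, called Pauli strings, form an orthonormal basis of $L^2$. Let $E_I$ project onto the strings supported in $I$, and let $P_x$ project onto those whose rightmost nontrivial factor is at $x$.

Let $\mathcal S\subset L^2$ be the Fréchet space with seminorms
$$|a|_n=\|a\|_2+\sup_{r\ge1}r^n\|a-E_{[-r,r]}a\|_2 .$$
It contains $\mathfrak A$ densely. The derivation $\delta$ extends continuously to $\mathcal S$, because $\|\delta a\|_2\le Cr\|a\|_2$ for $a$ supported in $[-r,r]$.

Put $\mathcal H=P_0L^2$. For $a\in\mathcal S$, we define
$$\hat a(k)=\sum_xe^{-\mathrm ikx}\,T^{-x}P_xa\in\mathcal H,\qquad [a]=\hat a(0).$$
If $\tau(a)=0$, then $\sum_xe^{\mathrm ikx}\tau(a^*T^xa')=\langle\hat a(k),\hat a'(k)\rangle$.

For local $a\in\mathcal H$, set $Ga=[\delta a]$ and $Ra=T^{-1}\mathrm i[h_0,a]$. The operator $R$ is bounded on $\mathcal H$. Since $\delta$ is skew-symmetric and extends supports by at most one site,
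$$\delta a=Ga+(T-1)Ra-(T^{-1}-1)R^*a.\tag{2.4}$$
Local vectors are analytic for $G$, so its closure, again denoted by $G$, is skew-adjoint. From (2.4) and continuity, every $a\in\mathcal S$ satisfies
$$\widehat{\delta a}(k)=G(k)\hat a(k),\qquad G(k)=G+(e^{-\mathrm ik}-1)R-(e^{\mathrm ik}-1)R^*.\tag{2.5}$$
Thus $G(k)=G+\mathrm ik\mathcal V+O(k^2)$ with $\mathcal V=-(R+R^*)$.

Let $\Pi$ be the orthogonal projection onto $\ker G$, and put
$$A=\Pi\mathcal V\Pi,\qquad s=[S^3_0].$$
The operator $A$ is bounded and self-adjoint. We have $Gs=0$ and $\mathcal Vs=[j_0]$. Let $\mu$ be the spectral measure of $A$ in the vector $s$; its total mass is $\frac14$. Spin reversal commutes with $\Pi$ and $A$, and a superscript "odd" denotes the odd part under this symmetry.

The next statement is a concrete form of the projection results of [16].

**Proposition 2.2.** *(a) For $a\in\mathcal S$, we have $[Ta]=[a]$ and $\Pi[\delta a]=0$. If $\delta a=(1-T)a^\sharp$ with $a^\sharp\in\mathcal S$, then $[a]\in\ker G$ and $A[a]=\Pi[a^\sharp]$.*

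*(b) The limits (2.2) exist, with $\mathcal D=\|\Pi[j_0]\|^2=\int v^2d\mu(v)$ and $\mathcal C(k)=\int e^{\mathrm ikv}d\mu(v)$.*

*Proof.* Part (a) follows from (2.5). For its last claim, apply $\Pi$, divide by $\mathrm ik$ and let $k\to0$. The formula for $\mathcal D$ is the mean ergodic theorem.

For $\mathcal C$, put $G_t=G(k/t)$ and $\psi_u=e^{\mathrm iukA}s\in\ker G$. The sum in (2.2) equals $\langle s,e^{tG_t}s\rangle$, and
$$e^{tG_t}s-\psi_1=\mathrm ik\int_0^1e^{(1-u)tG_t}(1-\Pi)\mathcal V\psi_u\,du+O(1/t).$$
Approximate $(1-\Pi)\mathcal V\psi_u$ uniformly by a step function with values of the form $G\chi$. Since $G\chi=G_t\chi+O(1/t)$, each step contributes $O(1/t)$. ∎

## 3 Local calculus

### 3.1 The Lax operator and its closure

In Sections 3 and 4, $\lambda=\pi\ell/m$. We set
$$\alpha=\frac\pi{2m},\qquad \varphi_k=\alpha+k\lambda,\qquad f_k^\pm=\cosh(\theta\pm\mathrm i\varphi_k),\qquad w_k=\sqrt{\sin^2\varphi_k-\sin^2\alpha}.$$
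Each $\varphi_k$ is an odd multiple of $\alpha$, so $w_k$ is real. For $0\le k\le m$, it vanishes exactly at $k=0,d_1,m$, where $0<d_1<m$ solves $d_1\ell\equiv-1\pmod m$. Modulo $\pi$, we have $\varphi_0\equiv\varphi_m\equiv\alpha$ and $\varphi_{d_1}\equiv-\alpha$.

The auxiliary space $V$ has basis $|1\rangle,\dots,|m\rangle$. The Lax operator $L(\theta)$ acts on the pair $|k,\uparrow\rangle,|k+1,\downarrow\rangle$ of $V\otimes\mathbb C^2$ by
$$\frac1{\sqrt{\sinh^2\theta+\cos^2\alpha}}\begin{pmatrix}f_k^+&\mathrm iw_k\\ \mathrm iw_k&f_k^-\end{pmatrix},\qquad 0\le k\le m,\tag{3.1}$$
where the missing vector is omitted for $k=0,m$. For real $\theta$, these matrices lie in $SU(2)$, so $L$ is unitary.

Because $w_{d_1}=0$, the operator $L$ preserves the splitting $V=V_1\oplus V_2$ into the levels $k\le d_1$ and $k>d_1$. The dimensions are $d_1$ and $d_2=m-d_1$. The fusion labels $d_1-1$ and $d_2-1$ add up to $m-2$, so they form a reflected pair in the closure relation.

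We write $L_x$ for $L$ acting on $V$ and the site $x$, and use a prime for $\partial_\theta$. With $\kappa=\frac12\sin\lambda$, we have the Sutherland relation [24]
$$\mathrm i[h_x,L_{x+1}L_x]=\kappa\,(L'_{x+1}L_x-L_{x+1}L_x').\tag{3.2}$$
Indeed, the scalar normalisation drops out, and the matrix elements reduce to
$$\begin{gathered}f^\pm_{k+1}=\Delta f_k^\pm\pm2\mathrm i\kappa (f_k^{\pm})',\qquad f^\pm_{k-1}=\Delta f_k^\pm\mp2\mathrm i\kappa (f_k^{\pm})',\\ w_k^2-w_{k-1}^2=2\mathrm i\kappa\big((f_{k-1}^-)'f_k^+-f_{k-1}^-(f_k^+)'\big).\end{gathered}\tag{3.3}$$
These conditions involve only the product of the two off-diagonal entries of each matrix (3.1). Hence (3.2) still holds if the upper entry $\mathrm iw_{d_1}=0$ is replaced by any constant $\varepsilon$. The resulting operator $L_\varepsilon$ is block triangular. At site $1$,
$$L^{-1}\partial_\varepsilon L_\varepsilon=b/f_{d_1}^+,\qquad b=|d_1\rangle\langle d_1+1|\otimes S_1^+ .\tag{3.4}$$
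The block $b$ drops out of the transfer matrix, but it is the object we need.

### 3.2 Local relations

Relation (3.2) is equivalent to
$$\delta L_x=K_xL_x-L_xK_{x-1},\qquad K_x=\big(\mathrm i[h_x,L_x]+\kappa L_x'\big)L_x^{-1}.\tag{3.5}$$
On $\mathrm{End}\,V\otimes\mathfrak A$, we define an automorphism and a derivation by
$$Ua=L_1^{-1}(Ta)L_1,\qquad Da=\delta a+[a,K_0].$$
They commute by (3.5). For real $\theta$, $K_0$ is anti-Hermitian, so both commute with the adjoint.

A *family* is a holomorphic function on $|\mathrm{Im}\,\theta|<\pi/4$ with values in $\mathrm{End}\,V\otimes\mathfrak A$ and fixed finite support. It has *type* $ij$ if it maps $V_j$ to $V_i$ and vanishes on the other summand. It is *closed*, with current $a^\sharp$, if $a^\sharp$ is a family and $Da=(1-U)a^\sharp$.

Differentiating (3.5) in $\theta$ shows that
$$q=L_1^{-1}L_1'\quad\text{is closed, with}\quad q^\sharp=-K_0'.$$
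Differentiating in $\varepsilon$ shows in the same way that $b$, of type $12$, is closed. Taking adjoints for real $\theta$, we see that $b^*$, of type $21$, is also closed.

For block-diagonal $z$, let $\langle z\rangle_i$ be the normalised trace of its block on $V_i$, including the trace over the spins. Put
$$p=2\arctan(\tanh\theta\tan\alpha),\qquad \vartheta=\frac{m\,p}{2d_1d_2}.\tag{3.6}$$
The function $p$ increases from $-\pi/m$ to $\pi/m$, with $p'=2\sin2\alpha/(\cosh2\theta+\cos2\alpha)$. By (3.1), the determinant of $L$ is $\pm e^{-\mathrm ip}$ on $V_1\otimes\mathbb C^2$ and $\pm e^{\mathrm ip}$ on $V_2\otimes\mathbb C^2$. Also $\langle K_0\rangle_i=\kappa\langle q\rangle_i$. Therefore
$$\langle q\rangle_1=-\frac{\mathrm ip'}{2d_1},\qquad\langle q\rangle_2=\frac{\mathrm ip'}{2d_2},\qquad\langle q^\sharp\rangle_i=-\kappa\langle q\rangle_i'.\tag{3.7}$$
We define the velocity
$$v(\theta)=\frac{\langle q^\sharp\rangle_2-\langle q^\sharp\rangle_1}{\langle q\rangle_2-\langle q\rangle_1}=\frac{\sin\lambda\,\sinh2\theta}{\cosh2\theta+\cos2\alpha}=v_0\sin p.\tag{3.8}$$
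It satisfies $v'>0$ on $\mathbb R$.

### 3.3 The point-splitting identity

For closed families $a$ and $\tilde a$, put
$$a\wedge\tilde a=(Ua^\sharp)\,\tilde a-a\,\tilde a^\sharp .$$
The current of $U^ra$ is taken to be $U^ra^\sharp$. We write $\equiv$ for equality modulo terms $(1-U)a_1+Da_2$, where $a_1$ and $a_2$ are families.

**Proposition 3.1.** *For every $r\in\mathbb Z$,*
$$b^*\wedge U^rq+(U^rq)\wedge b^*\equiv0.\tag{3.9}$$

*Proof.* We have $Ua\wedge U\tilde a\equiv a\wedge\tilde a$ and
$$a\wedge U\tilde a-a\wedge\tilde a\equiv(a^\sharp-Ua^\sharp)\tilde a+a(\tilde a^\sharp-U\tilde a^\sharp)=D(a\tilde a)\equiv0.$$
Either factor can therefore be shifted freely. Now differentiate $Db^*=(1-U)b^{*\sharp}$ in $\theta$, using $(Ua)'=Ua'+[Ua,q]$. This gives
$$[Ub^{*\sharp},q]-[b^*,q^\sharp]=(1-U)(b^{*\sharp})'.$$
The left side is equivalent to $b^*\wedge q+q\wedge Ub^*$. ∎

### 3.4 Removal of the auxiliary space

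Fix $\theta_0\in\mathbb R$. The following result is proved in Appendix A.1.

**Proposition 3.2.** *There are a disc centred at $\theta_0$ and a constant $c>0$ with the following property. For every block-diagonal family $z$, there are $\Omega_i(z)\in\mathcal S$ such that, uniformly on the disc,*
$$\|T^{-n}U^nz-\Omega(z)\|_6\le C_ze^{-cn},\qquad\Omega(z)=\Omega_1(z)1_{V_1}\oplus\Omega_2(z)1_{V_2}.\tag{3.10}$$
*For real $\theta$, each $\Omega_i$ is a $*$-homomorphism, and*
$$\tau(\Omega_iz)=\langle z\rangle_i,\qquad\Omega_iU=T\Omega_i,\qquad\Omega_iD=\delta\Omega_i.\tag{3.11}$$

The operators $\Omega_i(q)$ and $\Omega_i(q^\sharp)$ are even. To see this, combine spin reversal with reversal of the order of the levels of $V_i$. Since $\varphi_0+\varphi_{d_1}$ and $\varphi_{d_1}+\varphi_m$ lie in $\pi\mathbb Z$, this multiplies the diagonal entries of $L|_{V_i}$ by a common sign and preserves the others. After a further conjugation by $\mathrm{diag}((-1)^k)$ if necessary, $L|_{V_i}$ is mapped to $\pm L|_{V_i}$. This sign cancels in $q$, $q^\sharp$ and $U$.

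## 4 Quasiparticle densities and spin transport

### 4.1 Quasiparticle densities

Let $I$ be a small real interval around $\theta_0$, and let $g\in C_c^\infty(I)$. On the off-diagonal blocks, $U^y$ produces an oscillating phase $e^{\pm\mathrm iy\vartheta}$. Averaging over $\theta$ therefore gives decay in $y$, as we prove in Appendix A.2.

**Proposition 4.1.** *For families $a$ of type $21$ and $\tilde a$ of type $12$, the series $\sum_{y\in\mathbb Z}\int g\,\Omega_2(a\,U^y\tilde a)\,d\theta$ converges absolutely in $\mathcal S$. Each seminorm of its sum is bounded by a multiple of some $C^n$ norm of $g$.*

We may thus define
$$N_g(a)=\sum_{y\in\mathbb Z}\int g\,\Omega_2(a\,U^yb)\,d\theta,\qquad e_g=[N_g(b^*)]^{\rm odd}.\tag{4.1}$$
By (3.11),
$$N_g(Ua)=TN_g(a),\qquad N_g(Da)=\delta N_g(a).\tag{4.2}$$
In the second relation, the terms containing $Db=(1-U)b^\sharp$ telescope. Proposition 2.2(a) now gives $e_g\in\ker G$ and
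$$Ae_g=\Pi[N_g(b^{*\sharp})]^{\rm odd}.\tag{4.3}$$

### 4.2 Velocities

A distant even insertion can be replaced by its mean. This is proved in Appendix A.3.

**Proposition 4.2.** *Let $a$ be a family of type $21$, and let $z$ be $q$ or $q^\sharp$. As $r\to+\infty$, we have the weak limits in $\mathcal H$*
$$[N_g(a\,U^rz)]^{\rm odd}\rightharpoonup[N_{g\langle z\rangle_1}(a)]^{\rm odd},\qquad[N_g((U^rz)\,a)]^{\rm odd}\rightharpoonup[N_{g\langle z\rangle_2}(a)]^{\rm odd}.$$

Written out, the left side of (3.9) is
$$(Ub^{*\sharp})\,U^rq-b^*\,U^rq^\sharp+(U^{r+1}q^\sharp)\,b^*-(U^rq)\,b^{*\sharp}.$$
By (4.2), it is annihilated by $\Pi[N_g(\cdot)]$. We replace $g$ by $g/\vartheta'$, take odd parts and let $r\to\infty$. With (3.7), (3.8) and (4.3), we obtain
$$Ae_g=e_{vg}.\tag{4.4}$$

It follows that $f(A)e_g=e_{(f\circ v)g}$ for polynomials $f$. By approximation in $C^n$, this holds for all smooth $f$. Since $v'>0$, there are two consequences:

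* The vector $e_g$ lies in the spectral subspace of $A$ for $v(\operatorname{supp}g)$.
* The norm $\|e_g\|$ is unchanged when $g$ is multiplied by $e^{\mathrm i\omega\theta}$ with $\omega\in\mathbb R$.

### 4.3 Overlaps and norms

**Proposition 4.3.** *We have*
$$\langle s,e_g\rangle=-\frac14\int g\,d\theta.\tag{4.5}$$
*If $g(\theta)=\gamma((\theta-\theta_0)/\eta)$ with $\gamma\in C_c^\infty(\mathbb R)$, then*
$$\limsup_{\eta\downarrow0}\frac{\|e_g\|^2}\eta\le\frac\pi{2m\,p'(\theta_0)}\int|\gamma|^2.\tag{4.6}$$

The proof is in Appendix A.4.

### 4.4 The sum rule

*Proof of Theorem 2.1(i).* Take $\gamma\ge0$ supported in $[-1,1]$, and let $I_\eta=[\theta_0-\eta,\theta_0+\eta]$. Since $e_g$ lies in the spectral subspace for $v(I_\eta)$,
$$|\langle s,e_g\rangle|^2\le\mu\big(v(I_\eta)\big)\,\|e_g\|^2.$$
We insert (4.5) and (4.6), let $\eta\to0$, and then let $\gamma$ approach the indicator function of $[-1,1]$. This gives
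$$\liminf_{\eta\downarrow0}\frac{\mu(v(I_\eta))}{2\eta}\ge\frac{m\,p'(\theta_0)}{8\pi}\qquad\text{for every }\theta_0\in\mathbb R.$$
By Lebesgue's differentiation theorem, $\mu$ dominates the image under $v$ of the measure $\frac m{8\pi}p'(\theta)\,d\theta$. The mass of this measure is
$$\frac m{8\pi}\cdot\frac{2\pi}m=\frac14=\mu(\mathbb R),$$
so the two measures are equal. Equation (3.8) and Proposition 2.2(b) then give (2.3). ∎

### 4.5 Dependence on the anisotropy

**Proposition 4.4.** *On $(-1,1)$, we have $\mathcal D(\Delta)\ge(1-\Delta^2)/12$. Equality holds exactly at the points where $\mathcal D$ is continuous. These points form a dense $G_\delta$ set that contains no point $\cos(\pi\ell/m)$.*

*Proof.* The function $\mathcal D$ is the infimum over $t>0$ of $\|t^{-1}\int_0^te^{t'G}[j_0]\,dt'\|^2$. Each of these functions is continuous in $\Delta$ by Araki's theorem. Hence $\mathcal D$ is upper semicontinuous, and its continuity points form a dense $G_\delta$ set.

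By (2.3), at a root of unity the ratio $4\mathcal D/(1-\Delta^2)$ is the mean of $\sin^2p/\sin^2(\pi/m)$ over $[0,\pi/m]$. By concavity of the sine, this mean exceeds $\frac13$, and it tends to $\frac13$ as $m\to\infty$. Semicontinuity now gives the inequality everywhere. It follows that the lower limit of $\mathcal D$ at each point is $(1-\Delta^2)/12$, which proves the remaining claims. ∎

## 5 Conclusion

We have determined the spin Drude weight and the ballistic spin profile of the XXZ chain at infinite temperature, at all roots of unity and for $|\Delta|\ge1$. At roots of unity, the spin is carried by the field that joins the two auxiliary spaces paired by the closure relation. The proof does not classify the conserved charges, because the sum rule makes this unnecessary.

Two natural questions are not settled here. For irrational $\lambda/\pi$, the value $(1-\Delta^2)/12$ is obtained only on a dense $G_\delta$ set. At finite temperature, the algebraic identity (3.9) is unchanged, but our estimates rely on the trace state. It would also be interesting to apply the construction to the $s\ell(3)$ closure relations of [17], whose $Y$-system ends in a larger set of nodes.

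## A Proofs of the estimates

### A.1 Removal of the auxiliary space

*Proof of Proposition 3.2.* Let $M_n=L_0L_{-1}\cdots L_{1-n}$, so that $T^{-n}U^nz=M_n^{-1}zM_n$. We first take $z=X\in\mathrm{End}\,V_i$. Let $Y_n(X)$ be the part of $M_n^{-1}XM_n$ that is traceless on $V_i$. The other part is scalar on $V_i$ and is unaffected by further conjugations.

At $\theta=\theta_0$, let $\mathcal N$ be the space of those $X$ with $\mathrm{tr}_{V_i}(M_n^{-1}XM_n)=0$ for all $n\ge0$. We claim that $\mathcal N=0$.

Let $|o\rangle$ be the lowest level of $V_i$, and let $\Downarrow$ be the state with all $n$ spins down. When $L^{\pm1}$ meets a down spin, it never raises the level. It lowers a level $k>o$ with positive probability, since $w_{k-1}>0$, and the spin records the outcome. Hence, as $n\to\infty$, the components of $M_n^{\pm1}|k,\Downarrow\rangle$ on levels other than $o$ tend to zero.

Taking the expectation of the defining relation of $\mathcal N$ in $\Downarrow$ therefore gives $\langle o|X|o\rangle=0$ for $X\in\mathcal N$. The coefficients of the Pauli strings in $M_n^{-1}XM_n$ also lie in $\mathcal N$, so $\langle o|M_n^{-1}XM_n|o\rangle=0$. Now evaluate $M_n^{-1}XM_n$ between $M_n^{-1}|k,\Downarrow\rangle$ and $M_n^{-1}|k',\Downarrow\rangle$, and let $n\to\infty$. This gives $\langle k|X|k'\rangle=0$ and proves the claim.

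For traceless $X$, the norm $\|Y_n(X)\|_2$ is non-increasing in $n$, and it is constant only if $X\in\mathcal N$. By compactness, there are $n_0$ and $\rho<1$ such that $\|Y_{n_0}(X)\|_2\le\rho\|X\|_2$ for all traceless $X$. With a slightly larger $\rho$, this persists on a disc around $\theta_0$. Applying it to each Pauli coefficient of $Y_n$ shows that $\|Y_n\|_2$ decays exponentially there.

We also have $\|Y_n\|\le Ce^{Cn|\mathrm{Im}\,\theta|}$ and $\|Y_n\|_6\le\|Y_n\|_2^{1/3}\|Y_n\|^{2/3}$. So $\|Y_n\|_6$ decays exponentially on a smaller disc. The increments of the sequence $M_n^{-1}XM_n$ are $L_{-n}^{-1}Y_nL_{-n}-Y_n$, and (3.10) follows for $X$.

If $z$ is supported on the sites $x>-n$, the same conclusion holds with
$$\Omega_i(z)=\sum_{k,k'}T^{-n}\Omega_i\big(|k\rangle\langle k'|\big)\;\langle k|M_n^{-1}zM_n|k'\rangle.\tag{A.1}$$
Here the sum is over the levels of $V_i$, and the two factors act on disjoint sets of sites.

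The algebraic properties pass to the limit. For the last relation in (3.11), we use (3.5) to write
$$\delta(M_n^{-1}zM_n)=M_n^{-1}(Dz)M_n-[M_n^{-1}zM_n,K_{-n}].$$
The commutator tends to zero by (3.10). ∎

We record a consequence of (A.1). Suppose that $z(\theta)$ is supported in $[-r,r]$ and satisfies $\|z(\theta)\|\le C$ on $I$. Then $a=\int g\,\Omega_2(z)\,d\theta$ satisfies $\|a-E_{[-r-n,r+n]}a\|_2\le Ce^{-cn}$. This norm is also at most $\|a\|_2$, so
$$|a|_N\le C_N\,r^N\|a\|_2^{1/2}.\tag{A.2}$$

### A.2 Decay in the separation

Let $\mathcal E(X)$ be the normalised partial trace of $L^{-1}XL$ over the spin. By (3.10), $\mathcal E^n(X)\to\langle X\rangle_i$ on $\mathrm{End}\,V_i$. Thus $1-\mathcal E$ is invertible on traceless matrices.

Let $\tilde L$ equal $e^{\mathrm ip/2d_1}L$ on $V_1$ and $e^{-\mathrm ip/2d_2}L$ on $V_2$, and put $W_n=\tilde L_n\cdots\tilde L_1$.

**Proposition A.1.** *For $\theta\in I$ and small complex $\zeta$, we have $\|W_n(\theta+\zeta)^{\pm1}\|_6\le Ce^{Cn|\zeta|^2}$.*

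*Proof.* By (3.7), both blocks of $\tilde L^{-1}\tilde L'$ have zero trace. At the point $\theta$, we can therefore choose a block-diagonal matrix $X$, bounded uniformly on $I$, such that
$$u=\tilde L^{-1}\tilde L'+L^{-1}XL-X$$
has zero partial trace over the spin. Then
$$e^{\zeta X}\tilde L(\theta+\zeta)e^{-\zeta X}=\tilde L(\theta)\big(1+\zeta u+O(\zeta^2)\big).$$
Let $W$ act on $V$ and on other sites, and expand the sixth power of $\|(1+\zeta u+O(\zeta^2))W\|_6$ as a trace. The first-order terms vanish on taking the partial trace over the new spin. By Hölder's inequality, the higher terms total at most $C|\zeta|^2\|W\|_6^6$. Since $\tilde L(\theta)$ is unitary, induction on $n$ gives the bound. The inverse is treated in the same way. ∎

*Proof of Proposition 4.1.* For later use, we insert a block-diagonal family $z$, which may be $1$. For $r\ge0$, let $F_y$ denote either $\Omega_2(a\,(U^rz)\,U^y\tilde a)$ or $\Omega_2((U^rz)\,a\,U^y\tilde a)$.

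For $y\ge0$,
$$U^y\tilde a=e^{\mathrm iy\vartheta}\,W_y^{-1}(T^y\tilde a)W_y.$$
Apply (A.1) with a fixed $n$, and then Hölder's inequality to the three factors $U^rz$, $W_y^{-1}$ and $W_y$. This bounds $e^{-\mathrm iy\vartheta}F_y$ in $L^2$, uniformly in $r$ and $y$, within distance $c(1+|y|)^{-1/2}$ of $I$. For $y<0$, the same argument applies after writing $\Omega_2=T^y\Omega_2U^{-y}$.

Cauchy's estimates give, on $I$,
$$\big\|\partial_\theta^n(e^{-\mathrm iy\vartheta}F_y)\big\|_2\le C_n(1+|y|)^{n/2}.\tag{A.3}$$
Since $\vartheta'>0$, we may integrate by parts $n$ times. Uniformly in $r$, we obtain
$$\Big\|\int gF_y\,d\theta\Big\|_2\le C_n\|g\|_{C^n}(1+|y|)^{-n/2}.\tag{A.4}$$
With $z=1$, this and (A.2) prove the proposition. ∎

### A.3 Factorisation

*Proof of Proposition 4.2.* We treat the first limit. The second is obtained by replacing $\Omega_1(z)$ with $\Omega_2(z)$.

By (A.4) and (A.2), the terms of $N_g(a\,U^rz)$ with $|y|>r/4$ have a sum that tends to zero in $\mathcal S$. In the other terms, we replace $U^rz$ by $T^rE_{[-r/4,\infty)}\Omega(z)$. By (3.10) and (A.2), the error again tends to zero in $\mathcal S$.

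The block of the new insertion on $V_1$ is $\langle z\rangle_1+z_r$. Here $z_r$ is an even, traceless spin operator supported on the sites $x\ge3r/4$. For large $r$, it commutes with the other factors. Writing $F_y=\Omega_2(a\,U^yb)$, we find
$$N_g(a\,U^rz)=N_{g\langle z\rangle_1}(a)+\sum_{|y|\le r/4}\int g\,\tau(F_y)\,z_r\,d\theta+B_r+o(1),$$
where
$$B_r=\sum_{|y|\le r/4}\int g\,\big(F_y-\tau(F_y)\big)z_r\,d\theta.$$
The middle term is even, so it remains to show that $[B_r]\rightharpoonup0$.

In $P_xB_r$, the projection acts only on $z_r$. By (3.10), $\|P_xz_r\|_2\le Ce^{-c|x-r|}$ on the disc. The two factors have disjoint supports, so their $L^2$ norms multiply. Integration by parts with (A.3) then gives $\|P_xB_r\|_2\le Ce^{-c|x-r|}$. Hence $[B_r]$ is bounded.

Every Pauli string in $B_r$ has length at least $r/2-C$. So $[B_r]$ is eventually orthogonal to any fixed local vector, and it tends weakly to zero. ∎

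### A.4 Overlaps and norms

In this subsection, $F_y=\Omega_2(b^*U^yb)$, so that $F_{-y}=T^{-y}F_y^*$ for real $\theta$. For $y\ge1$, both $b^*U^yb$ and $F_y$ end at the site $y+1$, where they have the factor $S^+$.

*Proof of (4.5).* Let $J$ multiply $|k\rangle$ by $k$ minus the mean level of $V_2$. The operator $J+\sum_xS^3_x$ commutes with every $L_x$. For $z$ of type $22$, (3.10) therefore gives
$$\langle s,[\Omega_2z]\rangle=\lim_{n\to\infty}\Big\langle\Big(J+\sum_xS_x^3\Big)M_n^{-1}zM_n\Big\rangle_2=\Big\langle\Big(J+\sum_xS^3_x\Big)z\Big\rangle_2 .$$
The terms $F_y$ with $y\ne0$ contribute nothing, because $\tau(S^\pm)=\tau(S^3S^\pm)=0$.

The operator $b^*b$ projects onto $|d_1+1,\downarrow\rangle$. Its normalised trace is $1/2d_2$, and $J+S_1^3=-d_2/2$ on its range. Hence $\langle s,[F_0]\rangle=-\frac14$. Since $s$ is odd, (4.5) follows. ∎

*Proof of (4.6).* We first establish an approximate orthogonality in $y$. Let $y\ge1$. The operator $L_1b^*L_1^{-1}$ is a multiple of $b^*$, so the partial trace of $b^*U^yb$ over $V$ and site $1$ vanishes. Thus $E_{[2,\infty)}F_y=0$, and
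$$F_y=\sum_{n\ge0}F_{y,n},$$
where $F_{y,n}$ collects the Pauli strings whose leftmost site is $1-n$.

By (A.1), the bound (A.3) holds for $F_{y,n}$ with an extra factor $e^{-cn}$. For fixed $n$, different values of $y$ give strings of different lengths. The vectors $[F_{y,n}]$ are then orthogonal, even at different values of $\theta$. Consequently, bounds $\epsilon_ye^{-cn}$ on the components give a bound $C(\sum_y\epsilon_y^2)^{1/2}$ on their sum in $\mathcal H$.

Next, put $\hat\gamma(u)=\int\gamma(t)e^{\mathrm iut}dt$ and $a_y=\eta\,\hat\gamma(\eta\vartheta'(\theta_0)y)$. Then
$$\Big\|\int gF_{y,n}\,d\theta-a_yF_{y,n}(\theta_0)\Big\|_2\le C\eta\,e^{-cn}\min\big\{\eta y^{1/2}+\eta^2y,\ (1+\eta y)^{-2}\big\}.$$
The first bound comes from Taylor expansion at $\theta_0$. The second comes from integration by parts, each step of which gains a factor $(\eta y)^{-1/2}$ when $\eta y\ge1$. By dominated convergence, the squares of these bounds sum over $y$ to $o(\eta)e^{-2cn}$.

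The terms with $y<0$ are treated by taking adjoints, and the term $y=0$ is $O(\eta)$. With all $F_y$ now evaluated at $\theta_0$, we have
$$[N_g(b^*)]=\Sigma_++\Sigma_-+o(\eta^{1/2}),\qquad\Sigma_\pm=\sum_{\pm y\ge1}a_y[F_y],$$
and
$$\|\Sigma_-\|^2\le C\eta\int_{-\infty}^0|\hat\gamma|^2+o(\eta),\tag{A.5}$$
where $C$ does not depend on $\gamma$.

We now compute $\|\Sigma_+\|$. For $k\ge0$, the decomposition above gives $|\langle[F_y],[F_{y+k}]\rangle|\le Ce^{-ck}$. Write $\mathrm{Tr}=\mathrm{tr}_V\otimes\tau$. By (3.11) and cyclicity of the trace,
$$\langle[F_y],[F_{y+k}]\rangle=\tau\big((T^kF_y)^*F_{y+k}\big)=\frac1{d_2}\mathrm{Tr}\big((U^kb)\,b^*\,U^{y+k}(bb^*)\big).$$
By (3.10), as $y\to\infty$ this tends to
$$\frac1{d_2}\mathrm{Tr}\big((U^kb)b^*\big)\,\langle bb^*\rangle_1=\frac{\delta_{k,0}}{4d_1d_2}.$$
Plancherel's theorem and (3.6) now give
$$\|\Sigma_+\|^2=\frac1{4d_1d_2}\sum_{y\ge1}|a_y|^2+o(\eta)\le\frac{\pi\eta}{m\,p'(\theta_0)}\int|\gamma|^2+o(\eta).$$

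The vector $\Sigma_+$ ends with $S^+$ and its spin reversal ends with $S^-$, so the two are orthogonal. Hence $\|\Sigma_+^{\rm odd}\|^2=\frac12\|\Sigma_+\|^2$.

Finally, replace $\gamma(t)$ by $e^{-\mathrm i\omega t}\gamma(t)$. By Section 4.2, this does not change $\|e_g\|$. As $\omega\to+\infty$, the integral in (A.5) tends to zero, and (4.6) follows. ∎

## B The regime $|\Delta|\ge1$

Here we prove Theorem 2.1(ii). In this regime, the hierarchy does not close, and we use auxiliary spaces of arbitrarily large dimension $d$.

Rotating every second spin by $\pi$ about the third axis reverses $\Delta$, $t$ and $j_x$. We may therefore take $\Delta=\cosh\xi$ with $\xi\ge0$. It is enough to prove $\mathcal D=0$, since $\mu$ is then concentrated at $0$.

### B.1 Charges of large fusion level

For $\xi>0$, the relations (3.3) hold with $\kappa=\frac12\sinh\xi$ and
$$\varphi_k=\xi(k-\tfrac d2),\qquad f_k^\pm=\sin(\theta\pm\mathrm i\varphi_k),\qquad w_k^2=\sinh^2\varphi_d-\sinh^2\varphi_k.$$
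For $\xi=0$, they hold with $\kappa=\frac12$, $f_k^\pm=\theta\pm\mathrm i(k-\frac d2)$ and $w_k^2=k(d-k)$.

After normalisation, these weights define a unitary $L$ with auxiliary space $\mathbb C^d$, and $w_k>0$ for $0<k<d$. Hence $q$ is closed, and Proposition 3.2 holds with a single block.

We take $\theta=0$. On the pair $|k,\uparrow\rangle,|k+1,\downarrow\rangle$, the operator $L$ and a suitable constant multiple $\tilde q$ of $q$ act as
$$L=\mathrm i\begin{pmatrix}z_k&t_k\\t_k&-z_k\end{pmatrix},\qquad\tilde q=y_k\begin{pmatrix}z_k&t_k\\t_k&-z_k\end{pmatrix},$$
where
$$z_k=\frac{\sinh\varphi_k}{\sinh\varphi_d},\qquad y_k=\frac{\cosh\varphi_k}{\cosh\varphi_d},\qquad t_k=\sqrt{1-z_k^2}.$$
For $\xi=0$, these are $z_k=2k/d-1$ and $y_k=1$. For $0<k<d$, we have
$$t_k^2\ge\max\big\{4k(d-k)/d^2,\ 1-e^{-2\xi}\big\}.\tag{B.1}$$
On diagonal matrices, $\mathcal E$ is the symmetric stochastic matrix
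$$(\mathcal EX)_k=X_k+\tfrac12\big(t_k^2\nabla X_k-t_{k-1}^2\nabla X_{k-1}\big),\qquad\nabla X_k=X_{k+1}-X_k.\tag{B.2}$$

Choose a real diagonal $X$ with $t_k^2\nabla X_k=2k/d-1-y_kz_k$. Its gradient is zero for $\xi=0$, and it is bounded uniformly in $d$ for $\xi>0$. The Hermitian operator
$$u=\tilde q+UX-X-1/d$$
is therefore bounded uniformly in $d$. Its partial trace over the spin is zero. The partial trace of $S_1^3u$ is $J/d$, where $J_k=k-\frac{d+1}2$.

By Proposition 2.2(a), the vectors
$$Q_d=[\Omega(\tilde q)]=T^{-1}\Omega(u)$$
lie in $\ker G$. They are bounded uniformly in $d$.

### B.2 Overlaps with bilinear observables

Let $f\in C_c^\infty(0,\infty)$, $a\in\mathcal H$ and $\chi\in\{s,j_{-1}\}$. For large $d$, put
$$B_f(a,\chi)=\frac1d\sum_rf(r/d^2)\,(T^{-r}a)\,\chi\in\mathcal H .$$
The terms are orthogonal, so $\|B_f(a,\chi)\|\le C_f\|a\|$.

**Proposition B.1.** *There are bounded sequences $\Lambda_d(f,\chi)$ such that, for all $a\in\mathcal H$,*
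$$\langle Q_d,B_f(a,\chi)\rangle=2\Lambda_d(f,\chi)\,\langle s,a\rangle+o(1)\qquad(d\to\infty).\tag{B.3}$$
*Moreover, $\Lambda_d(f',s)\not\to0$ for some $f\in C_c^\infty(0,\infty)$.*

*Proof.* By density, we may take $a$ supported in $[1-n,0]$. Tracing out the sites to the right of $-r$ gives
$$\langle Q_d,(T^{-r}a)\chi\rangle=\tau\big(a\,\Omega(\mathcal E^{r-2}X_\chi)\big).$$
Here $X_\chi$ is bounded uniformly in $d$. It is diagonal, by conservation of $J+\sum_xS_x^3$, and $X_s=\mathcal EJ/d$. The left side of (B.3) is thus
$$d\,\big\langle a\,(M_n^{-1}HM_n-H)\big\rangle,\qquad H=d^{-2}\sum_rf(r/d^2)\,\mathcal E^{r-2}X_\chi.$$

Summation by parts gives $(1-\mathcal E)H=O(d^{-2})$. By (B.2), the sequence $\Phi_k=t_k^2\nabla H_k$ has increments $O(d^{-2})$ and vanishes at $k=0,d$. By (B.1), $d\,\nabla H_k$ is bounded.

It follows that $Z_x=d(L_x^{-1}HL_x-H)$ is bounded and tridiagonal in the level. For every $\epsilon>0$, its entries change by $o(1)$ from one level to the next in the range $\epsilon d\le k\le(1-\epsilon)d$. The same is true of $L_y$. Hence, for $x\ne y$, the commutator $[Z_x,L_y]$ tends to zero in the normalised $L^2$ norm. Telescoping gives, in that norm,
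$$d\,(M_n^{-1}HM_n-H)=\sum_{x=1-n}^0Z_x+o(1).$$
The normalised trace of $Z_x$ over the levels is $2S_x^3\sum_k\Phi_k$. This proves (B.3), with
$$\Lambda_d=\sum_k\Phi_k=2\,\mathrm{tr}\big(J(1-\mathcal E)H\big).$$

For the last claim, put $\Gamma_d(r)=d^{-3}\mathrm{tr}(J\mathcal E^rJ)$. We have $|\Gamma_d(r)|\le\Gamma_d(0)\to\frac1{12}$ and
$$|\Gamma_d(r+1)-\Gamma_d(r)|\le d^{-3}\,\mathrm{tr}\big(J(1-\mathcal E)J\big)\le d^{-2}.$$
Along a subsequence, $\Gamma_d(\lfloor xd^2\rfloor)$ therefore converges locally uniformly to a bounded continuous function $\Gamma(x)$. Summation by parts shows that $\Lambda_d(f',s)\to2\int f''\Gamma$ along this subsequence.

If this limit vanished for all $f$, then $\Gamma$ would be affine, and hence identically $\frac1{12}$. However, the equation $(1-\mathcal E)Y=J$ is solved by $t_k^2\nabla Y_k=k(d-k)$, and (B.1) allows $\|Y\|\le d^3$. For every $n$, we get
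$$\sum_{r<n}\Gamma_d(r)=d^{-3}\,\mathrm{tr}\big(J(1-\mathcal E^n)Y\big)\le Cd^2.$$
So $\int_0^x\Gamma\le C$ for all $x$, a contradiction. ∎

### B.3 Vanishing of the Drude weight

*Proof of Theorem 2.1(ii).* For local $a\in\mathcal H$, we use (2.4) and $\delta S_0^3=j_{-1}-j_0$, and sum by parts in $r$. This gives
$$d^2\,GB_f(a,s)=d^2B_f(Ga,s)-B_{f'}(\mathcal Va,s)+B_{f'}(a,j_{-1})+O(d^{-2}\|a\|).$$
Local vectors form a core for $G$, so the relation extends to $a=\Pi[j_0]$. For this vector,
$$Ga=0,\qquad\langle s,a\rangle=\langle s,[j_0]\rangle=0,\qquad\langle s,\mathcal Va\rangle=\mathcal D.$$
Taking the scalar product with $Q_d\in\ker G$ and using (B.3), we obtain $\mathcal D\,\Lambda_d(f',s)\to0$. With the function $f$ of Proposition B.1, this forces $\mathcal D=0$. ∎
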